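\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}{Example}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\reg}{G_{\mathrm{reg}}}

\title[Reducible cocycles with several frequencies]{On the density of reducible cocycles with several frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Quasi-periodic cocycle, reducibility, compact Lie group, multiplicative integral, unique ergodicity, commuting triple}

\begin{document}

\begin{abstract}
Over a generic translation of the torus of dimension two or three, a smooth cocycle with values in a compact connected Lie group is a $C^\infty$-limit of reducible cocycles if and only if it is homotopic to a constant. No smallness is assumed. Global density theorems of this kind were known for one frequency only. It follows that a generic null-homotopic cocycle is uniquely ergodic.

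The word `generic' cannot be replaced by `almost every'. Over each Diophantine translation with at least two frequencies there is an open set of null-homotopic $G_2$-cocycles that are not ergodic and become reducible only on a finite cover.
\end{abstract}
\maketitle

\section{Introduction}

By Floquet's theorem, a linear differential equation with periodic coefficients can be brought to constant coefficients by a periodic substitution. The corresponding question for quasi-periodic coefficients is usually asked about cocycles. Let $G$ be a compact connected Lie group, written as a matrix group, and let $\T^d=\R^d/\Z^d$. A \emph{cocycle} with $d$ frequencies is a pair $(\alpha,A)\in\T^d\times C^\infty(\T^d,G)$, acting on $\T^d\times G$ by
\[
(x,g)\mapsto(x+\alpha,\,A(x)g)\,.
\]
It is \emph{reducible} if
\begin{equation}\label{eq.red}
A(x)=B(x+\alpha)\,C\,B(x)^{-1}
\end{equation}
for some $B\in C^\infty(\T^d,G)$ and $C\in G$, and it is a \emph{coboundary} if one can take $C=1$. All maps below are smooth, and they are approximated in the $C^\infty$ topology.

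A map of the form~\eqref{eq.red} is null-homotopic, and so is any limit of such maps. The \emph{global density problem} asks whether there is any other obstruction to approximation by reducible cocycles. For Abelian $G$ and a minimal translation there is none, as one sees by truncating a Fourier series.

For non-Abelian $G$ two kinds of results are known. If $\alpha$ is Diophantine, there is a local theory, valid for any $d$ but only near the constants~\cite{Kr1,El}. If $d=1$, there is a global theory: Krikorian~\cite{Kr2} proved density for $G=SU(2)$ and almost every $\alpha$, and Karaliolios~\cite{Ka1} extended this to semisimple groups, with $B$ defined on a finite cover if necessary. These proofs use renormalization by continued fractions. For $d\ge2$, to our knowledge, global density has not been established for any non-Abelian $G$, even if $\alpha$ is allowed to vary.

We solve the problem for generic $\alpha$ when $d=2$ and $d=3$. The result (Theorem~\ref{thm.main} and Corollary~\ref{cor.erg}) is this. \emph{For $\alpha$ in a residual subset of $\T^d$, $d\le3$, every null-homotopic $A$ is a limit}
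\[
A(x)=\lim_{j\to\infty}B_j(x+\alpha)\,B_j(x)^{-1}\,,
\]
\emph{and a generic null-homotopic $A$ gives a uniquely ergodic cocycle.} The case $d=3$ is the more delicate one. It is the first dimension in which collisions of eigenvalues of $A$ survive perturbation.

One might expect, as for $d=1$, the same density for almost every $\alpha$. We show that this is false for every $d\ge2$ (Theorem~\ref{thm.g2}). The questions that we leave open are listed in the last section, together with the relations to earlier work.

\section{Multiplicative integrals and the number of frequencies}

Denote by $\mathcal N_d$ the set of cocycles $(\alpha,A)$ with $A$ null-homotopic. It is a Polish space. Unless we say otherwise, a limit of cocycles is a limit of pairs, so that $\alpha$ may vary. Conjugation by a fixed $B$, which replaces $A$ by $B(x+\alpha)A(x)B(x)^{-1}$, is a homeomorphism of $\mathcal N_d$ preserving the set of coboundaries. The iterates of a cocycle are $(m\alpha,A_m)$, where $A_m(x)=A(x+(m-1)\alpha)\cdots A(x)$.

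We shall alternate between discrete and continuous time. A \emph{system} is a pair $(\omega,F)\in\R^n\times C^\infty(\T^n,\g)$, where $\g$ is the Lie algebra of $G$. Its multiplicative integral $Y_t$ is defined by
\[
\partial_tY_t(x)=F(x+t\omega)\,Y_t(x)\,,\qquad Y_0=1\,,
\]
and depends continuously on $(\omega,F)$. The system is a \emph{pure gauge} if $F=\partial_\omega B\,B^{-1}$ for some $B\colon\T^n\to G$. Then $Y_t(x)=B(x+t\omega)B(x)^{-1}$. Consider two statements.
\begin{itemize}
\item[$C_d(G)$:] Every cocycle $(0,A)\in\mathcal N_d$ is a limit of coboundaries.
\item[$S_n(G)$:] The pure gauges are dense among the systems on $\T^n$.
\end{itemize}
Applying $S_d(G)$ to the system $(0,F)$ and taking $t=1$, we see that
\begin{equation}\label{eq.exp}
S_d(G)\ \Longrightarrow\ \text{every cocycle $(0,e^F)$ on $\T^d$ is a limit of coboundaries.}
\end{equation}

In the opposite direction one gains a dimension. Let $F\colon\Sigma\times\T^1\to\g$, where $\Sigma=\T^d$, and let $\alpha\in\R^d$. The \emph{monodromy of slope $\alpha$} is the map $W\colon\Sigma\to G$ obtained by integrating $F$ multiplicatively along the paths $t\mapsto(y+t\alpha,t)$, $0\le t\le1$ (compare the multiplicative fiber integral of~\cite{Vo}). For slope $0$ we allow $\Sigma$ to be any compact manifold, possibly with boundary.

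A monodromy is null-homotopic. Conversely, if $Y_t$ is a homotopy from $1$ to $W$ that is stationary near both ends, then $F(y+t\alpha,t)=\partial_tY_t(y)\,Y_t(y)^{-1}$ has monodromy $W$.

\begin{lm}\label{lm.mon}
Let $F$ have monodromy $W$ of slope $\alpha$, and let $\alpha_j\to\alpha$ and $W_j\to W$. For large $j$ there are $F_j\to F$ having monodromy $W_j$ of slope $\alpha_j$. If all the slopes are $0$, then $F_j=F$ over the set where $W_j=W$.
\end{lm}

\begin{proof}
Let $Y^j_t(y)$ be the multiplicative integral of $F$ along $(y+t\alpha_j,t)$. Since $(Y_1^j)^{-1}W_j\to1$, we can write this map as $e^{\xi_j}$ with $\xi_j\to0$. Fix a function $\chi(t)$ equal to $0$ near $t=0$ and to $1$ near $t=1$, and put
\[
F_j(y+t\alpha_j,t)=F(y+t\alpha_j,t)+\chi'(t)\,Y^j_t(y)\,\xi_j(y)\,Y^j_t(y)^{-1}.
\]
The multiplicative integral of $F_j$ is $Y_t^j\,e^{\chi(t)\xi_j}$, which equals $W_j$ at $t=1$.
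\end{proof}

\begin{prop}\label{prop.up}
$C_d(G)$ implies $S_{d+1}(G)$, and $S_{d+1}(G)$ implies that the coboundaries are dense in $\mathcal N_d$.
\end{prop}

\begin{proof}
A system with $\omega=(\alpha,1)$ and monodromy $W$ is a pure gauge if and only if $(\alpha,W)$ is a coboundary. In one direction, restrict $B$ to $\T^d\times\{0\}$. In the other, if $W(y)B(y)=B(y+\alpha)$, the formula $\tilde B(y+t\alpha,t)=Y_t(y,0)B(y)$, $t\in\R$, defines a map on $\T^{d+1}$ with $\partial_\omega\tilde B=F\tilde B$.

Assume $C_d(G)$. It suffices to approximate the systems with rational $\omega\ne0$. Automorphisms of the torus and the rescalings $(\omega,F)\mapsto(\lambda\omega,\lambda F)$ preserve pure gauges, so we may take $\omega=(0,1)$. If $W$ is the monodromy, there are coboundaries $(\alpha_j,W_j)\to(0,W)$. By Lemma~\ref{lm.mon} they come from systems $((\alpha_j,1),F_j)\to(\omega,F)$, and these are pure gauges.

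Assume $S_{d+1}(G)$. An element of $\mathcal N_d$ is the monodromy of a system $((\alpha,1),F)$. Approximate this system by pure gauges, rescale them so that the last frequency is $1$, and take monodromies.
\end{proof}

To use~\eqref{eq.exp} we need logarithms. Let $G$ be simple and simply connected for the moment. We recall some standard facts~\cite[\S5]{Bou}. Choose a maximal torus $H$ with Lie algebra $\mathfrak h$. Normalize the roots $\gamma$ so that $e^\theta$ acts on the root spaces by $e^{2\pi i\gamma(\theta)}$. Then $\pi_1(H)$ is the coroot lattice. Let $\gamma_1,\dots,\gamma_r$ be the simple roots and $\gamma_0$ the highest root. Every $g\in G$ can be written as $ke^\theta k^{-1}$ with a unique $\theta$ in the alcove
\[
\Delta=\{\theta\in\mathfrak h:\ \gamma_1(\theta)\ge0,\dots,\gamma_r(\theta)\ge0,\ \gamma_0(\theta)\le1\}\,.
\]
The centralizer of $e^\theta$ is connected, and its roots are those with $\gamma(\theta)\in\Z$. Each open face of $\Delta$ defines a submanifold of $G$, called a stratum. Its codimension is the dimension of the semisimple part of the centralizer. The interior of $\Delta$ gives the open set $\reg\cong G/H\times\operatorname{int}\Delta$. The open walls give strata of codimension $3$, and all other strata have codimension at least $6$. Put
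\[
Z=\{ke^\theta k^{-1}:\ k\in G,\ \theta\in\Delta,\ \gamma_0(\theta)=1\}\,.
\]
This is a closed, conjugation-invariant union of strata of codimension at least $3$, and $1\notin Z$. For $SU(2)$ it is the point $-1$.

Let $\mu\in\mathfrak h$ be such that all $\gamma(\mu)$ are integers, so that $e^\mu$ is central. Let $U_\mu\subset G$ be the open set where no root takes a non-zero integer value on $\theta-\mu$. On $U_\mu$ define
\[
\log_\mu(ke^\theta k^{-1})=k(\theta-\mu)k^{-1},\qquad\text{so that}\quad g=e^\mu\,e^{\log_\mu g}\,.
\]
This is well defined, because the centralizer of $e^\theta$ fixes $\theta-\mu$. It is continuous and commutes with conjugations. It is smooth, because $\exp$ is a local diffeomorphism at $k(\theta-\mu)k^{-1}$. We write $\log$ for $\log_0$. Its domain is $U_0=G\setminus Z$.

\begin{prop}\label{prop.two}
The statements $C_1(G)$, $S_2(G)$, $C_2(G)$ and $S_3(G)$ hold for every compact connected $G$.
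\end{prop}

\begin{proof}
Let $A\colon\T^d\to G$ be null-homotopic, $d\le2$. Lift it to the universal cover of $G$, which is a product of a vector group and simple groups. After a small perturbation, the component of $A$ in each simple factor takes only regular values. Hence we may assume that $A=e^F$.

If $d=1$, we can moreover write $A=ke^\theta k^{-1}$, where $k\colon\T^1\to G$ and $\theta$ maps $\T^1$ to the Lie algebra of a maximal torus. Indeed, principal torus bundles over a circle are trivial. Add to $\theta$ a constant of size $O(1/m)$ so that the resulting $\theta_m$ satisfies $\exp\bigl(m\int_0^1\theta_m\bigr)=1$. Then $B(x)=k(x)\exp\bigl(m\int_0^x\theta_m\bigr)$ is periodic, and
\[
B(x+\tfrac1m)B(x)^{-1}=k(x+\tfrac1m)\,\exp\Bigl(m\int_x^{x+1/m}\theta_m\Bigr)\,k(x)^{-1}\longrightarrow A(x)\,.
\]
This proves $C_1(G)$. Proposition~\ref{prop.up} gives $S_2(G)$. Then~\eqref{eq.exp} gives $C_2(G)$, and Proposition~\ref{prop.up} gives $S_3(G)$.
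\end{proof}

\section{The density theorem}

For $d=3$ the map $A$ can meet $Z$ transversally, so $\log A$ need not exist. We shall use two different logarithms on two complementary slabs. Until Theorem~\ref{thm.main}, the group $G$ is simple and simply connected, and hence $2$-connected.

It will be enough to remove the intersections with $Z$ from an iterate.

\begin{lm}\label{lm.per}
Let $\beta\in\T^3$ have finite order $m$. If $A_m$ avoids $Z$, then $(\beta,A)$ is a limit of coboundaries.
\end{lm}

\begin{proof}
Put $X=\frac1m\log A_m$. From $A_m(x+\beta)=A(x)A_m(x)A(x)^{-1}$ we get $X(x+\beta)=A(x)X(x)A(x)^{-1}$. Hence the iterates of $A'=Ae^{-X}$ over $\beta$ are $A'_j=A_je^{-jX}$, and $A'_m=1$. So $(\beta,A')$ generates a free action of $\Z/m$ on $\T^3\times G$. The quotient is a principal $G$-bundle over the torus $\T^3/\langle\beta\rangle$. It has a section because $G$ is $2$-connected. This means that $(\beta,A')$ is a coboundary.

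After a conjugation we may assume that $A'=1$. Then $A=e^X$ and $X(x+\beta)=X(x)$. Apply $S_3(G)$ and~\eqref{eq.exp} on $\T^3/\langle\beta\rangle$. We obtain vectors $\beta_j\to0$ and $\beta$-periodic maps $B_j$ with $B_j(x+\beta_j)B_j(x)^{-1}\to A(x)$. By periodicity, these maps are also coboundaries over $\beta+\beta_j$.
\end{proof}

Now we choose the second logarithm. The root $\gamma_0$ belongs to some basis of the root system. Let $\mu\in\mathfrak h$ be the element on which $\gamma_0$ equals $1$ and the other roots of this basis vanish. Then $U_\mu$ contains $\reg$. It also contains the stratum of codimension $3$ in $Z$, where only $\pm\gamma_0$ take integer values. The centralizer $L$ of $\mu$ is compact and connected. Its fundamental group is the quotient of the coroot lattice by the other coroots of the basis. Thus
\[
\pi_1(L)\cong\Z\,,\quad\text{with generator }\gamma_0^\vee\,.
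\]
Over $\reg$ there is a principal $L$-bundle
\[
Q=\{(g,k)\in\reg\times G:\ k\mu k^{-1}=\log g-\log_\mu g\}\,.
\]
Let $c\in H^2(\reg;\Z)$ be the first obstruction to a section of $Q$. The pull-back of $Q$ to a closed connected oriented surface is trivial if and only if $c$ vanishes on this surface.

The value of $c$ on a small sphere linking $Z$ is $\pm1$. To see this, let $\theta$ lie in the open wall $\gamma_0=1$, and let $K\cong SU(2)$ be the subgroup associated with $\gamma_0$. Then $Ke^\theta$ is a slice transverse to $Z$ at $e^\theta$. So a linking sphere is the orbit, under conjugation by $K$, of a nearby regular element of $H$. Over this sphere, $Q$ is induced from the Hopf bundle $K\to S^2$ by the coroot $\gamma_0^\vee$.

For a primitive vector $\nu\in\Z^3$, the sets $\Pi_s=\{x\in\T^3:\nu\cdot x\equiv s \bmod 1\}$ are two-dimensional tori. We call them \emph{planes}. A \emph{slab} is the closed region between two parallel planes.

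\begin{lm}\label{lm.slab}
Every null-homotopic map $\T^3\to G$ can be approximated by maps $A$ that either avoid $Z$ or have the following property. There is a slab $R'$ such that $A^{-1}(Z)\subset R'$, $A(R')\subset U_\mu$, $A(\partial R')\subset\reg$, and $A^*Q$ is trivial over $\partial R'$.
\end{lm}

\begin{proof}
Make $A$ transverse to the strata. Then $P=A^{-1}(G\setminus\reg)$ is finite and is mapped into the strata of codimension $3$. Suppose that $P_0=A^{-1}(Z)$ is not empty. The class $A^*c\in H^2(\T^3\setminus P;\Z)$ is dual to a class in $H_1(\T^3,P;\Z)$. Represent the latter by a sum $\sigma$ of oriented straight segments with ends in $P$. Each $p\in P_0$ occurs in $\partial\sigma$ with multiplicity $\varepsilon_p=\pm1$.

We claim that
\begin{equation}\label{eq.sum}
\sum_{p\in P_0}\varepsilon_p=0\,.
\end{equation}
Take a homotopy, transverse to the strata, from $A$ to a regular constant. It misses the strata of codimension at least $6$. So the preimage of $Z$ is a compact $1$-manifold with boundary $P_0$, and its arcs match the points of $P_0$ in pairs. The lateral surface of a thin tube around an arc is mapped to $\reg$. It bounds the sum of the two small spheres around the ends of the arc. Hence the two multiplicities cancel, which proves~\eqref{eq.sum}.

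Let $b\in\R^3$ be the sum of the displacement vectors of the segments of $\sigma$. On a plane disjoint from $P$ and co-oriented by $\nu$, the value of $A^*c$ is
\begin{equation}\label{eq.int}
\sigma\cdot\Pi_s=\nu\cdot b+O(1)\,,
\end{equation}
where the error is at most the number of segments. Let $\nu$ run through a sequence of distinct primitive vectors whose directions tend to a direction orthogonal to $b$. Then $|\nu|\to\infty$ and $\nu\cdot b=o(|\nu|)$. For each $\nu$ choose a thin slab $R'$ disjoint from $P$, bounded by planes $\Pi_{s-\delta}$ and $\Pi_{s+\delta}$.

We move the points of $P_0$ into $\Pi_s$. For $p\in P_0$ fix a function $\chi_p$, independent of $\nu$, equal to $1$ near $p$ and to $0$ near the rest of $P$. Put
\[
f(x)=x+\sum_{p\in P_0}\chi_p(x)\,t_p\,\frac{\nu}{|\nu|^2}\,,\qquad t_p\equiv s-\nu\cdot p\pmod 1\,.
\]
Let $n_p$ be the intersection number of $\Pi_{s-\delta}$ with the segment from $p$ to $p+t_p\nu/|\nu|^2$. Adding $1$ to $t_p$ adds $1$ to $n_p$. Take $t_p\in[0,1)$ for all $p$ but one, and choose the remaining $t_p$ so that
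\begin{equation}\label{eq.zero}
\sigma\cdot\Pi_{s-\delta}+\sum_{p\in P_0}\varepsilon_pn_p=0\,.
\end{equation}
By~\eqref{eq.int}, all the $t_p$ are $o(|\nu|)$. So $f$ tends to the identity, and $A\circ f^{-1}\to A$.

The only points of $R'$ where $A\circ f^{-1}$ is not regular are those of $f(P_0)\subset\Pi_s$. The dual chain for $A\circ f^{-1}$ is $\sigma$ plus the above segments taken with the signs $\varepsilon_p$. Therefore the pull-back of $c$ vanishes on $\Pi_{s-\delta}$ by~\eqref{eq.zero}, and then on $\Pi_{s+\delta}$ by~\eqref{eq.sum}.
\end{proof}

\begin{prop}\label{prop.three}
$C_3(G)$ holds for every simple and simply connected $G$.
\end{prop}

\begin{proof}
A map avoiding $Z$ is covered by Lemma~\ref{lm.per} with $m=1$. So let $A$ and $R'$ be as in Lemma~\ref{lm.slab}. After an automorphism of $\T^3$ the planes are $x_3=\mathrm{const}$. Let $R$ be the complementary slab, and let $\Pi=R\cap R'$, a union of two planes. Let $N$ be a thin neighborhood of $\Pi$, made of planes, on which $A$ is regular.

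A section of $A^*Q$ over $N$ is a map $k\colon N\to G$. It is null-homotopic, because $G$ is $2$-connected. So it extends to $\T^3$ after $N$ has been shrunk. Replace $(0,A)$ by the conjugate cocycle $(0,k^{-1}Ak)$, and put
\[
F=\log A\ \text{ on }R\cup N\,,\qquad F'=\log_\mu A\ \text{ on }R'\cup N\,.
\]
Then $A=e^F$ and $A=e^\mu e^{F'}$ on the respective domains. On $N$ we now have $F-F'=\mu$. Since $F$ and $F'$ commute, both take values there in the Lie algebra $\mathfrak l$ of $L$.

Fix an open neighborhood $\mathcal U$ of $(0,A)$. We shall find in it a cocycle to which Lemma~\ref{lm.per} applies.

First we make the cocycle a coboundary over $\Pi$. Regard $(0,F|_\Pi)$ as one system on $\T^2$ for the group $L\times L$. By $S_2(L\times L)$, there are $\beta\in\R^2$ and $B\colon\Pi\to L$ such that $\beta$ and
\[
E=\partial_\beta B\,B^{-1}-F|_\Pi
\]
are as small as we like. Keeping $B$ and moving $\beta$ slightly, we may assume that $\beta=v/m$, where $v\in\Z^2$ is primitive and $m$ is a positive integer. Such vectors are dense, since every direction is a limit of directions of arbitrarily long primitive vectors. We regard $\beta$ as the element $(\beta,0)$ of $\T^3$, which has order $m$. Using a fixed cut-off function of $x_3$, extend $E$ to a small $\mathfrak l$-valued function supported in $N$.

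The flow $x\mapsto x+t\beta$ preserves every plane. Let $Y_t$ and $Y'_t$ be the multiplicative integrals along this flow of $F+E$ on $R\cup N$ and of $F'+E$ on $R'\cup N$. As $\mu$ is central in $\mathfrak l$, we have $Y_t=e^{t\mu}Y'_t$ on $N$. Hence
\begin{equation}\label{eq.glue}
\tilde A=Y_1\ \text{ on }R\,,\qquad \tilde A=e^\mu\,Y'_1\ \text{ on }R'
\end{equation}
is a smooth map on $\T^3$. If $\beta$ and $E$ are small enough, $(\beta,\tilde A)\in\mathcal U$. Since $e^\mu$ is central in $G$, the iterate $\tilde A_m$ equals $Y_m$ on $R$ and $e^{m\mu}Y'_m$ on $R'$. On $\Pi$ it equals $B(x+v)B(x)^{-1}=1$.

From now on $\beta$ is fixed, and we move $\tilde A_m$ off $Z$. Because $v$ is primitive, the orbits of the flow are circles of least period $m$. They identify $R$ with $\Sigma\times\T^1$, where $\Sigma$ is an annulus. After a rescaling of time, the restriction $W$ of $Y_m$ to $\Sigma\times\{0\}$ is a monodromy of slope $0$. The other values of $Y_m$ are conjugate to values of $W$.

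Now $W=1\notin Z$ on $\partial\Sigma$, and $\dim\Sigma=2$, while $Z$ has codimension $3$. So an arbitrarily small change of $W$ away from $\partial\Sigma$ makes it avoid $Z$. By Lemma~\ref{lm.mon}, this change is produced by an arbitrarily small change of $F+E$ on $R$ that vanishes near $\Pi$. Treat $e^{m\mu}Y'_m$ on $R'$ in the same way.

After these changes, \eqref{eq.glue} still defines a smooth cocycle in $\mathcal U$, and its $m$-th iterate avoids $Z$. By Lemma~\ref{lm.per}, $\mathcal U$ contains a coboundary.
\end{proof}

We can now prove the main result.

\begin{thm}[Global density]\label{thm.main}
Let $G$ be a compact connected Lie group and let $1\le d\le3$. There is a residual set of $\alpha\in\T^d$ for which the closure of
\[
\{B(x+\alpha)B(x)^{-1}:\ B\in C^\infty(\T^d,G)\}
\]
in $C^\infty(\T^d,G)$ is the set of all null-homotopic maps. Moreover, the pure gauges are dense among all systems on $\T^{d+1}$.
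\end{thm}

\begin{proof}
Let $G$ be simple and simply connected. By Propositions~\ref{prop.up}, \ref{prop.two} and~\ref{prop.three}, the coboundaries are dense in $\mathcal N_d$. Let $\mathcal O_i$ be a countable base of non-empty open sets in the space of null-homotopic maps. The set of $\alpha$ such that $B(x+\alpha)B(x)^{-1}$ lies in $\mathcal O_i$ for some $B$ is open, and we have just seen that it is dense. Take the intersection over $i$.

If $G$ is the circle, every minimal $\alpha$ will do. Write $A=e^{2\pi i\phi}$ and approximate $\phi$ by a real trigonometric polynomial whose mean lies in $\Z^d\cdot\alpha+\Z$. The result is a coboundary.

A general $G$ is covered by a finite product of groups of these two types, and null-homotopic maps lift to the cover. It remains to intersect the residual sets of the factors. In particular $C_d(G)$ holds, and $S_{d+1}(G)$ follows from Proposition~\ref{prop.up}.
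\end{proof}

\begin{rem}
One can change $\alpha$ in a coboundary without changing $B$. So for $d\le3$ the coboundaries with Diophantine frequencies are dense in $\mathcal N_d$.
\end{rem}

\begin{cor}\label{cor.erg}
Let $d\le3$. For a residual set of $\alpha\in\T^d$, the maps $A$ for which $(\alpha,A)$ is uniquely ergodic on $\T^d\times G$ are residual among the null-homotopic maps.
\end{cor}

\begin{proof}
We use the category argument of Fathi and Herman~\cite{FH}. Let $\varphi$ be a continuous function on $\T^d\times G$ with zero Haar integral, and let $\epsilon>0$. Let $\mathcal E(\varphi,\epsilon)$ be the open set of those $\Phi\in\mathcal N_d$ for which
\[
\sup\Bigl|\frac1n\sum_{j=0}^{n-1}\varphi\circ\Phi^j\Bigr|<\epsilon\quad\text{for some }n\,.
\]
We claim that all these sets are dense. Conjugations permute them, and the coboundaries are dense. So it suffices to show that $(\alpha,1)$ lies in the closure of each of them when $q\alpha=0$ for some positive integer $q$.

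Choose a loop $u\colon\T^1\to G$ whose distribution is so close to Haar measure that $\bigl|\iint\varphi(x,u(\tau)g)\,dx\,d\tau\bigr|<\epsilon$ for all $g\in G$. Put $B(x)=u(lqx_1)$. If the integer $l$ is large, then $\bigl|\int\varphi(x,B(x)g)\,dx\bigr|<\epsilon$ for all $g$. For minimal $\alpha'$, the averages of $\varphi$ under the cocycle $(\alpha',B(x+\alpha')B(x)^{-1})$ converge uniformly to these integrals. So this cocycle belongs to $\mathcal E(\varphi,\epsilon)$. It tends to $(\alpha,1)$ as $\alpha'\to\alpha$, which proves the claim.

Intersect the sets $\mathcal E(\varphi,1/j)$ over all $j$ and a countable dense family of $\varphi$. For a cocycle in the intersection, Haar measure is the only invariant probability measure. The Kuratowski--Ulam theorem completes the proof.
\end{proof}

\section{Examples}

\begin{ex}
Let $G=SU(2)\cong S^3$ and let $\alpha$ be generic. For $d=2$, Theorem~\ref{thm.main} says that every cocycle is a limit of reducible ones. For $d=3$ it says that the degree of $A\colon\T^3\to S^3$ is the only obstruction.

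The second statement does not follow from~\eqref{eq.exp} alone. The exponential map has rank $1$ at every preimage of $-1$. So if $A(p)=-1$ and $A$ is a local diffeomorphism at $p$, no map close to $A$ has the form $e^F$.
\end{ex}

\begin{ex}
Let $G=G_2$, the automorphism group of the octonions. The standard grading of the octonions by $(\Z/2)^3$ gives a subgroup $\Gamma\cong(\Z/2)^3$ of $G$. It acts on the seven imaginary units by seven distinct characters. Its centralizer in $SO(7)$ therefore consists of diagonal matrices and is finite. In particular, $\Gamma$ fixes no non-zero vector of $\g$.
\end{ex}

The second example shows that some restriction on $\alpha$ is necessary in Theorem~\ref{thm.main}. Recall that $\alpha$ is \emph{Diophantine} if there are $\kappa,\tau>0$ with $\operatorname{dist}(n\cdot\alpha,\Z)\ge\kappa|n|^{-\tau}$ for all non-zero $n\in\Z^d$. Almost every $\alpha$ is Diophantine.

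\begin{thm}\label{thm.g2}
Let $d\ge2$ and let $\alpha\in\T^d$ be Diophantine. There is a non-empty open set of null-homotopic maps $A\colon\T^d\to G_2$ for which $(\alpha,A)$ is not reducible and has a non-constant smooth invariant function.
\end{thm}

\begin{proof}
Lift $\alpha$ to $\R^d$ and put $\omega=(\alpha,1)$. Let $\rho\colon\Z^{d+1}\to\Gamma$ be the reduction modulo $2$ of the last three coordinates. The flat $G$-bundle defined by $\rho$ is pulled back from $\T^3$, so it is trivial as a smooth bundle. Thus there is a map $D_0\colon\R^{d+1}\to G$ with
\begin{equation}\label{eq.equiv}
D_0(x+n)=D_0(x)\rho(n)\,,\qquad n\in\Z^{d+1}.
\end{equation}
The function $F_0=\partial_\omega D_0\,D_0^{-1}$ is periodic. We first show that every $F$ close to $F_0$ equals $\partial_\omega D\,D^{-1}$ for some $D$ satisfying~\eqref{eq.equiv}.

Let $\mathcal V$ be the tame Fr\'echet space of the functions $f\colon\R^{d+1}\to\g$ with $f(x+n)=\rho(n)^{-1}f(x)\rho(n)$. Such a function is $2\Z^{d+1}$-periodic. Its mean is fixed by $\Gamma$, hence zero. By Fourier series and the Diophantine condition, $\partial_\omega$ has a tame inverse on $\mathcal V$.

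We use Hamilton's implicit function theorem with quadratic error~\cite[Theorem III.3.3.1]{Ham}. It concerns a smooth tame map $\Psi(f,X)$ between tame spaces with $\Psi(0,0)=0$. Suppose that near the origin
\[
\partial_X\Psi(f,X)\,V(f,X)h=h+q\bigl(\Psi(f,X),h\bigr)\,,
\]
where $V$ is smooth tame and linear in $h$, and $q$ is smooth tame and bilinear. Then the equation $\Psi(f,X)=0$ has a solution $X$ for every small $f$.

For $f,X\in\mathcal V$ put $\Psi(f,X)=e^{-X}fe^X-e^{-X}\partial_\omega e^X$. Differentiation gives
\[
\partial_X\Psi\cdot\dot X=[\Psi,\eta]-\partial_\omega\eta\,,\qquad
\eta=J(X)\dot X\,,\qquad J(X)=\frac{1-e^{-\operatorname{ad}X}}{\operatorname{ad}X}\,.
\]
So the hypothesis holds with $Vh=-J(X)^{-1}\partial_\omega^{-1}h$ and $q(\Psi,h)=-[\Psi,\partial_\omega^{-1}h]$. Solving for $f=D_0^{-1}(F-F_0)D_0$, we obtain the required map $D=D_0e^X$.

Let $A^0$ be the monodromy of $F_0$ of slope $\alpha$. It is null-homotopic. By Lemma~\ref{lm.mon}, every $A$ close to $A^0$ is the monodromy of some $F$ close to $F_0$. Writing $D(y)$ for $D(y,0)$, we get
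\begin{equation}\label{eq.model}
A(y)=D(y+\alpha)\,a\,D(y)^{-1},\qquad a=\rho(0,\dots,0,1)\,.
\end{equation}
Hence $(y,g)\mapsto\Gamma D(y)^{-1}g$ is a smooth invariant map of $\T^d\times G$ onto $\Gamma\backslash G$. This gives the invariant functions.

Suppose that $A$ also has the form~\eqref{eq.red}. Choose a non-zero $\xi\in\g$ commuting with $C$, and put $w=D^{-1}B\,\xi\,B^{-1}D$. Then $w(y+\alpha)=a\,w(y)\,a^{-1}$ and $w(y+n)=\rho(n,0)^{-1}w(y)\rho(n,0)$ for $n\in\Z^d$. So $w$ is invariant under the dense subgroup $2\Z\alpha+2\Z^d$ of $\R^d$. It is therefore a non-zero constant, and this constant is fixed by $\Gamma$. That is impossible.
\end{proof}

\section{Discussion}

For two and three frequencies, category and measure give opposite answers. Over a generic translation, reducible cocycles are dense and uniquely ergodic ones are generic among the null-homotopic cocycles, for every compact connected group. Over almost every translation, both statements fail for $G_2$. The construction in Theorem~\ref{thm.g2} has no analog for $d=1$ and simply connected $G$, since two commuting elements of such a group lie in a common torus.

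The closest earlier results are the one-frequency density theorems of Krikorian~\cite{Kr2} and Karaliolios~\cite{Ka1}. They hold for a full-measure set of $\alpha$, and we claim no novelty for the case $d=1$ of Theorem~\ref{thm.main}. Generic unique ergodicity near the constants was found by Eliasson~\cite{El} for $SO(3)$ and any number of Diophantine frequencies. Karaliolios~\cite{Ka2} obtained a global version for one variable frequency. The category argument in Corollary~\ref{cor.erg} belongs to the method of Anosov and Katok~\cite{AK}, in the form given to it in~\cite{FH}; for skew products see also Nerurkar~\cite{Ne}. It applies inside the closure of the coboundaries. What we add is the identification of this closure.

Two further ingredients are borrowed. The charge $\pm1$ of a collision of eigenvalues is familiar from the theory of Berry's phase~\cite{Si}, and~\eqref{eq.sum} is a form of the Nielsen--Ninomiya theorem~\cite{NN}. Commuting triples that do not lie in a torus, and the corresponding flat bundles over $\T^3$, were studied by Witten~\cite{Wi} and classified by Borel, Friedman and Morgan~\cite{BFM}.

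Two cases of the density problem are not settled here. First, the cocycles~\eqref{eq.model} become reducible on the cover $\R^d/2\Z^d$. We do not know whether, for a fixed Diophantine $\alpha$ and $d\ge2$, the cocycles reducible on some finite cover are dense among the null-homotopic ones. In particular, Theorem~\ref{thm.g2} says nothing about $SU(2)$. Second, we do not know whether Theorem~\ref{thm.main} holds for $d\ge4$. There $A^{-1}(Z)$ has positive dimension, and the proof of Lemma~\ref{lm.slab} does not apply.

\end{document}
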